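\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\pp}{\mathbb P}
\newcommand{\rr}{\mathbb R}
\newcommand{\mX}{\mathcal X}
\newcommand{\mL}{\mathcal L}
\newcommand{\mG}{\mathcal G}
\newcommand{\bone}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\ul}{\underline{\ell}}
\newcommand{\ol}{\overline{\ell}}
\newcommand{\ep}{\hfill\ensuremath{\Box}}

\title[Exact jump sizes and uniqueness on networks]{Exact Jump Sizes and Uniqueness for Mean Field Systems on Networks Interacting Through Hitting Times}
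\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Following \cite{NS2}, \cite{FS2}, we study mean field systems on networks with singular interaction through hitting times. For Brownian driving processes we (i) determine the smallest possible jump at every positive time, which characterizes the times of fragility with no gap at the critical Perron--Frobenius eigenvalue, and (ii) prove that the solution making these jumps is globally unique and is the limit of the finite particle systems. The network is arbitrary, and (ii) requires only a local regularity condition on the initial densities. Examples with two types show that, for general bounded initial densities, both the characterization at time zero and uniqueness fail. For a single type no condition is needed: the one-dimensional supercooled Stefan problem has a unique physical solution for every initial distribution. The proofs rest on a time change that turns a solution into a strict supersolution, and on an $L^1$ contraction for the integrated density.
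\end{abstract}

\maketitle

\section{Introduction}

This paper concerns infinite populations of diffusing particles in which a particle dies upon reaching zero, and its death pushes the particles connected to it towards zero. The feedback can kill a positive fraction of the population in a single instant. The equations of motion determine neither the times nor the sizes of these jumps. One therefore asks when a jump is unavoidable, how large it has to be, and whether making the smallest possible jumps singles out one solution.

For a homogeneous Brownian population, the system is a probabilistic form of the supercooled Stefan problem, with applications to neurons \cite{DIRT} and to systemic risk \cite{NS1}, \cite{HLS}. The smallest jump is identified in \cite{DIRT}, \cite{HLS}, and solutions that always make it are called \emph{physical}. By \cite{CRS}, \cite{LS2}, there is a least solution and it is physical. Uniqueness of physical solutions is proved in \cite{DNS} for bounded densities that change monotonicity finitely often on compacts, in \cite{LS1} for weak feedback, and in \cite{MS} for certain oscillating densities. Munoz \cite{Mu} shows that uniqueness for a short time implies global uniqueness. Blore and Hambly \cite{BH} obtain uniqueness for bounded densities whenever the jumps of the least solution do not accumulate at time zero. To our knowledge, the case of a general initial distribution, listed as open in \cite{CRS}, has remained open.

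Less is known on networks. Nadtochiy and Shkolnikov \cite{NS2} introduce the model with finitely many types and call a state \emph{fragile} if it forces a jump. Their Theorem 3.3 gives fragility when a logarithmic Perron--Frobenius eigenvalue $\varrho$ is positive, and excludes it when $\varrho$ is negative. For $\varrho=0$ they give only a sufficient condition. They leave open the size of the jump, uniqueness, and the convergence of the finite systems. Feinstein and S{\o}jmark \cite{FS1}, \cite{FS2} propose a \emph{cascade condition} for the jump size and conjecture that the finite systems select it. They prove uniqueness under a smallness condition that rules out jumps, or else up to the first explosion time, and leave open the existence of solutions obeying the cascade condition beyond their first jump. Sparse graphs, a different regime, are treated in \cite{GY}.

Our contribution has two parts. First, we prove that, for Brownian particles with type-dependent drifts and volatilities, the smallest possible jump at any positive time is exactly the one given by the cascade condition (Theorem \ref{thm:main}). This yields a necessary and sufficient condition for fragility. It holds on every network, for every initial distribution, and for every continuous monotone interaction function. It also holds at time zero if the initial densities are regular, in a sense that includes the class of \cite{DNS}.

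Second, we address uniqueness. Physical solutions always exist, and for regular initial densities there is exactly one, through all of its jumps (Theorem \ref{thm:uniq}). The finite systems converge to it (Corollary \ref{cor:N}). One would like to remove the hypothesis on the initial densities. We do so for a single type (Theorem \ref{thm:one}), which settles the uniqueness question for the supercooled Stefan problem. On networks it cannot be removed. With two types and bounded densities, the cascade condition can predict total extinction from a state that is not fragile (Proposition \ref{prop:ex}), and physical solutions need not be unique (Theorem \ref{thm:non}).

We do not treat common noise. For the non-Brownian driving processes allowed in \cite{NS2} we prove only one half of the characterization (Theorem \ref{thm:exist}). The other half is false in that generality (Remark \ref{rmk:ito}).

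The rest of the paper is arranged as follows. Section \ref{se:def} constructs two extremal solutions. Section \ref{se:frag} shows that they coincide for regular data and deduces the jump size. Section \ref{se:uniq} is devoted to uniqueness and the finite systems. The appendices contain the time change argument and the $L^1$ contraction.

\section{Definition and existence of extremal solutions}
\label{se:def}

Let $\mX$ be a finite set of types, $C:\mX\to[0,\infty)$ a function, and $\kappa$ a stochastic kernel on $\mX$. Let $Z^x$, $x\in\mX$, be continuous processes with $Z^x_0>0$. The system of \cite{NS2} is
\begin{equation}\label{sys}
\begin{split}
&Y^x_t=Z^x_t+C(x)\int_{\mX}g\big(\pp(\tau^{x'}>t)\big)\,\kappa(x,\dd x'),\quad t\le\tau^x,\\
&\tau^x=\inf\{t\ge0:\,Y^x_t\le0\},\quad x\in\mX.
\end{split}
\end{equation}
We assume throughout that $g:[0,1]\to(-\infty,0]$ is continuous and non-decreasing, with $g(1)=0$. The case $g=\log$ is discussed in Remark \ref{rmk:log}.

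It is convenient to take the losses $\ell^x_t=\pp(\tau^x\le t)$ as the unknown. Inequalities between vectors are understood in every coordinate, strict ones included, and scalars are identified with constant vectors. For $l\in[0,\infty)^{\mX}$ and for non-decreasing right-continuous $\ell:[0,\infty)\to[0,\infty)^{\mX}$, put
\begin{equation*}
\Psi^x(l)=-C(x)\int_{\mX}g\big((1-l^{x'})^+\big)\,\kappa(x,\dd x'),\quad
\Gamma[\ell]^x_t=\pp\big(Z^x_s\le\Psi^x(\ell_s)\text{ for some }s\le t\big).
\end{equation*}
We call $\Psi^x(\ell)$ the \emph{boundary} of type $x$. Since it is upper semicontinuous, $\Gamma[\ell]^x$ is the distribution function of the time at which $Z^x$ reaches it. The map $\Gamma$ is monotone, and $\Gamma[\ell]_t$ depends only on $\ell|_{[0,t]}$. Solutions of \eqref{sys} correspond to the fixed points of $\Gamma$, which we also call solutions.

We call $\ell$ an \emph{$\eps$-supersolution} if $\Gamma[\ell]+\eps\le\ell$, and a \emph{supersolution} if this holds with $\eps=0$. An $\eps$-supersolution on a bounded time interval extends to $[0,\infty)$ by a large constant. We set $\ell_{0-}=0$ and $\Delta\ell_t=\ell_t-\ell_{t-}$.

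Given a solution on $[0,t)$, an additional loss $d\in[0,\infty)^{\mX}$ at time $t$ would kill the masses
\begin{equation}\label{Phi}
\Phi^x_t(d)=\pp\big(\tau^x\ge t,\;Y^x_{t-}\le\Psi^x(\ell_{t-}+d)-\Psi^x(\ell_{t-})\big),\quad x\in\mX.
\end{equation}
The map $\Phi_t$ depends only on the \emph{state} at time $t$, that is, on the measures $\mu^x_{t-}=\pp(\tau^x\ge t,\,Y^x_{t-}\in\cdot\,)$.

\begin{definition}
A vector $d$ is \emph{blocking} at time $t$ if $\Phi_t(d)<d$. The \emph{cascade} $D_t$ is the coordinatewise infimum of all blocking vectors. A solution is \emph{physical} if $\Delta\ell_t=D_t$ for all $t\ge0$. A solution on $[0,t)$ is in a \emph{fragile} state at time $t$ if all of its continuations have $\Delta\ell_t\ne0$.
\end{definition}

The minimum of two blocking vectors is blocking, so $D_t$ is a decreasing limit of blocking vectors. It is also the limit, as $\eps\downarrow0$, of the least fixed points of $\Phi_t+\eps$. This is the cascade condition of \cite{FS1}, \cite{FS2}, written for finitely many types. For one type and $g(z)=z-1$ it is the usual physical jump condition
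\[
\Delta\ell_t=\inf\{d>0:\ \pp(\tau\ge t,\,Y_{t-}\le Cd)<d\}.
\]

The next theorem needs no further assumption on $\{Z^x\}_{x\in\mX}$. The use of monotonicity to construct least solutions is taken from \cite{CRS}, \cite{LS2}.

\begin{theorem}\label{thm:exist}
\begin{enumerate}[(a)]
\item Every solution on $[0,t)$ has a least continuation, and the latter satisfies $\Delta\ell_s\le D_s$ for all $s\ge t$. In particular, there is a least solution $\ul$, and a state with $D_t=0$ is not fragile.
\item For $\eps>0$ there is a least $\eps$-supersolution $\ell^\eps$. The decreasing limit $\ol=\lim_{\eps\downarrow0}\ell^\eps$ is a solution with $\ol_0=D_0$. It dominates every solution that satisfies $\Delta\ell_t\le D_t$ for all $t\geq0$.
\end{enumerate}
\end{theorem}

\noindent\textbf{Proof. (a).} An infimum of non-decreasing right-continuous functions has the same two properties. Let $\ell$ be the infimum of all supersolutions that agree with the given solution on $[0,t)$. By monotonicity, $\Gamma[\ell]\le\ell$. Then $\Gamma[\ell]$ is one of these supersolutions, so $\Gamma[\ell]=\ell$.

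Let $d$ be blocking at a time $s\ge t$, and let $\ell'$ equal $\ell$ on $[0,s)$ and $\ell_{s-}+d$ afterwards. Then $\Gamma[\ell']_s=\ell_{s-}+\Phi_s(d)<\ell'_s$. By right-continuity, $\ell'$ is a supersolution up to some time larger than $s$. Hence $\Delta\ell_s\le d$.

\smallskip

\noindent\textbf{(b).} The same argument produces $\ell^\eps$ and gives $\ell^\eps=\Gamma[\ell^\eps]+\eps$. The compact sets $\{s\le t:\,Z^x_s\le\Psi^x(\ell^\eps_s)\}$ decrease to the corresponding set for $\ol$. Thus $\Gamma[\ell^\eps]\downarrow\Gamma[\ol]$, and $\ol$ is a solution. Each $\ell^\eps_0$ is blocking at time $0$. Conversely, a vector that is blocking at time $0$ is a constant $\eps$-supersolution on a short time interval, for small $\eps$. So $\ol_0=D_0$.

Finally, let $\ell$ be a solution with $\Delta\ell\le D$, and suppose that $t=\inf\{s:\,\ell_s\not\le\ell^\eps_s\}$ is finite. The vector $d=\ell^\eps_t-\ell_{t-}\geq0$ is blocking for $\ell$ at time $t$, because $\ell_{t-}+\Phi_t(d)\le\Gamma[\ell^\eps]_t<\ell^\eps_t$. Hence $\ell\le\ell^\eps$ on $[0,t]$, and therefore $\ell_t\le\Gamma[\ell^\eps]_t<\ell^\eps_t$. By right-continuity, this contradicts the definition of $t$. \ep

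\begin{rmk}\label{rmk:log}
If $g(0+)=-\infty$, as for $g=\log$, one can modify $g$ on $[0,1/n]$ to make it bounded. This changes neither the solutions nor the cascades while $\ell_t$ and $\ell_{t-}+D_t$ stay below $1-1/n$. Our results therefore apply to such $g$ for as long as every type has survivors.
\end{rmk}

\section{Characterizing the size of a forced jump}
\label{se:frag}

The following assumption is in force from here on.

\begin{assumption}\label{ass:B}
For every $x\in\mX$, $Z^x=Z^x_0+W^x$, where $W^x_t=\alpha^xt+\sigma^xB_t$, $\alpha^x\in\rr$, $\sigma^x>0$, and $B$ is a standard Brownian motion independent of $Z^x_0$. The law of $Z^x_0$ is denoted by $\mu^x$.
\end{assumption}

In this setting, $\ell$ jumps at time $t$ if and only if some $Y^x$ does, so our notion of fragility is that of \cite{NS2}.

\begin{definition}\label{def:reg}
A finite measure on $(0,\infty)$ is \emph{regular} (for type $x$) if it has a density $f$ such that, for every $a\ge0$, one of the following holds on some interval $(a,a+\delta)$:
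\begin{enumerate}
\item[(R1)] $f$ has bounded variation and is bounded away from zero;
\item[(R2)] $y\mapsto e^{-2\alpha^xy/(\sigma^x)^2}f(y)$ is non-decreasing.
\end{enumerate}
\end{definition}

Step functions with finitely many steps are regular. For $\alpha^x\le0$, so are the bounded densities that change monotonicity finitely often on compacts. Here is the main result of this section.

\begin{theorem}\label{thm:main}
Consider a solution on $[0,t)$. Suppose that $t>0$, or that $t=0$ and all $\mu^x$ are regular. Then every continuation satisfies $\Delta\ell_t\ge D_t$, and the least continuation satisfies $\Delta\ell_t=D_t$. In particular, the state at time $t$ is fragile if and only if $D_t\neq0$.
\end{theorem}

The proof uses restarts. To accommodate them, we allow the $\mu^x$ to have total masses $|\mu^x|\le1$, and $\Psi$ to be any continuous non-decreasing map with $\Psi(0)=0$ and $\Psi(l)=\Psi(l\wedge|\mu|)$, where $|\mu|=(|\mu^x|)_{x\in\mX}$. Theorem \ref{thm:exist} holds for such systems with the same proof. By the Markov property, the continuations of a solution from $[0,t)$ correspond to the solutions of the system with initial measures $\mu^x_{t-}$ and map $\Psi(\ell_{t-}+\cdot)-\Psi(\ell_{t-})$. We can equally restart after the jump at $t$, from $\pp(\tau^x>t,\,Y^x_t\in\cdot\,)$ and $\Psi(\ell_t+\cdot)-\Psi(\ell_t)$.

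The next two statements are proved in Appendix A.

\begin{lemma}\label{le:reg}
For every solution on $[0,t)$ with $t>0$, the measures $\mu^x_{t-}$ are regular, and their densities have finite limits at zero.
\end{lemma}

\begin{proposition}\label{prop:loc}
Let all $\mu^x$ be regular, and let $\ell$ be a solution with $\ell_0=0$. Then there is a $T>0$ with the following property. For every $\delta>0$, there are an $\eps>0$ and an $\eps$-supersolution $\hat\ell$ such that $\hat\ell_s\le\ell_{s+\delta}+\delta$ for all $s\in[0,T]$.
\end{proposition}

To construct $\hat\ell$, we let the boundaries move as they do for $\ell$, and we freeze the motion of all particles whenever the loss of some type comes close to its value under $\ell$. The main work is to show that the total frozen time is small. The estimates are made for one type at a time, which is why the network plays no role.

\begin{proposition}\label{prop:core}
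For every $t>0$, $\ol$ is the least continuation of $\ol|_{[0,t)}$. If all $\mu^x$ are regular, the same holds for $t=0$, that is, $\ol=\ul$.
\end{proposition}

\noindent\textbf{Proof.} Let $\ell\le\ol$ be the least continuation in question, and suppose that $t^*=\inf\{s:\,\ell_s\ne\ol_s\}$ is finite. Restart $\ell$ after its jump at $t^*$, and let $\Gamma'$ be the operator of the new system. Its initial measures are regular, by Lemma \ref{le:reg} if $t^*>0$ and by hypothesis otherwise. Apply Proposition \ref{prop:loc} to $\ell_{t^*+\cdot}-\ell_{t^*}$, with $\delta<T/2$. It suffices to prove that
\begin{equation}\label{goal}
\ol_s\le\ell_{s+2\delta}+\delta,\quad s\in[t^*,t^*+T/2],
\end{equation}
since letting $\delta\downarrow0$ then contradicts the definition of $t^*$. If $t^*=0$, then $\ell_0+\hat\ell$ is an $\eps$-supersolution of the original system, and \eqref{goal} follows.

Let $t^*>0$. For $t'\in((t^*-\delta)^+,t^*)$ and $\eps'>0$, define
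\[
\check\ell=\ell^{\eps'}\ \text{ on }[0,t'),\qquad \check\ell_{t'+s}=\ell_{t^*}+\hat\ell_s,\quad s\ge0.
\]
As $\eps'\downarrow0$, $\ell^{\eps'}_{t'}\downarrow\ell_{t'}$. Since $\hat\ell_0\ge\eps$, the function $\check\ell$ is non-decreasing for small $\eps'$. Fix a type and drop it from the notation. Let $k_s(z)$ be the probability that $z+W_r>\Psi(\ell_{t^*}+\hat\ell_r)$ for all $r\le s$, and let $\check\tau$ be the hitting time associated with $\check\ell$. Then
\[
|\mu|-\Gamma[\check\ell]_{t'+s}=\E[k_s(Z_{t'});\,\check\tau\ge t'],\qquad
|\mu|-\ell_{t^*}-\Gamma'[\hat\ell]_s=\E[k_s(Z_{t^*});\,\tau>t^*].
\]
We have $\pp(\check\tau<t',\,\tau>t^*)\le\ell^{\eps'}_{t'}-\ell_{t'}$. Moreover, $k_s$ is monotone with values in $[0,1]$, and $Z_{t'}$ has a density bounded by $(\sigma\sqrt{t'})^{-1}$. Therefore
\[
\E|k_s(Z_{t^*})-k_s(Z_{t'})|\le(\sigma\sqrt{t'})^{-1}\,\E|W_{t^*-t'}|.
\]
Choosing first $t'$ close to $t^*$ and then $\eps'$ small, we get $\Gamma[\check\ell]_{t'+s}\le\ell_{t^*}+\Gamma'[\hat\ell]_s+\eps/2$ for all $s\geq0$ and all types. Thus $\check\ell$ is an $(\eps'\wedge\eps/2)$-supersolution. Hence $\ol\le\check\ell$, which gives \eqref{goal}. \ep

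\medskip

\noindent\textbf{Proof of Theorem \ref{thm:main}.} By Lemma \ref{le:reg}, a restart reduces the claim to the case of $t=0$ and regular $\mu^x$. There, every solution dominates $\ul$, and $\ul_0=\ol_0=D_0$ by Proposition \ref{prop:core} and Theorem \ref{thm:exist}(b). \ep

\medskip

The following corollary recovers the spectral criterion of \cite{NS2} and shows how the critical case is decided.

\begin{corollary}
Let $t>0$, $\ell_{t-}<1$, and $g\in C^1((0,1])$. Let $p^x$ be the limit at zero of the density of $\mu^x_{t-}$, and let $e^\varrho$ be the spectral radius of the matrix
\[
A_{xx'}=p^x\,C(x)\,\kappa(x,\{x'\})\,g'(1-\ell^{x'}_{t-}).
\]
\begin{enumerate}[(a)]
\item The state is fragile if $\varrho>0$, and it is not fragile if $\varrho<0$.
\item Let $\varrho=0$, and let $A$ be irreducible, with positive left and right eigenvectors $w$ and $v$. Suppose that $\Phi_t(d)=Ad+Q(d)+o(|d|^k)$, where $Q$ is continuous and homogeneous of degree $k>1$. Then the state is fragile if $w\cdot Q(v)>0$, and it is not fragile if $w\cdot Q(v)<0$.
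\end{enumerate}
\end{corollary}

\noindent\textbf{Proof.} Suppose that $d(s)$, $s\in[0,s_0]$, is a continuous nonnegative curve with $d(0)=0$ and $\Phi_t(d(s))\ge d(s)$. Then every blocking vector $d$ exceeds the whole curve. Otherwise, at the first $s$ with $d(s)\not<d$, some coordinate would satisfy $d^x=d^x(s)\le\Phi^x_t(d(s))\le\Phi^x_t(d)<d^x$. So $D_t\ge d(s_0)$.

For (a), note that $\Phi_t(d)=Ad+o(|d|)$. If $\varrho>0$, use the curve $sv$, with a nonnegative Perron--Frobenius eigenvector $v$. If $\varrho<0$, choose $v>0$ with $Av<v$; then $sv$ is blocking for small $s>0$. For (b), normalize $w\cdot v=1$, put $\gamma=w\cdot Q(v)$, and solve $z-Az=Q(v)-\gamma v$. The curve $d(s)=sv+s^kz$ satisfies $\Phi_t(d(s))-d(s)=\gamma s^kv+o(s^k)$, and both claims follow. \ep

\medskip

We end the section by showing that the regularity hypothesis at time zero cannot be dropped. Let $\mX=\{1,2\}$, $g(z)=z-1$, $C(1)=C(2)=C$, and let $\kappa(x,\cdot)$ be uniform. Both types then have the boundary $\Psi(\ell)=\frac C2(\ell^1\wedge1+\ell^2\wedge1)$. Take $\alpha^1=\alpha^2=0$, $\sigma^1=1$, $\sigma^2=\sigma$. With $E=\bigcup_{k\in\mathbb Z}[\frac342^k,2^k)$, let $\mu^1$ and $\mu^2$ be the restrictions of the Lebesgue measure to $(0,2)\cap E$ and $(0,2)\setminus E$. Both are probability measures, and their distribution functions satisfy $F^1(y)+F^2(y)=y$ on $[0,2]$.

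\begin{proposition}\label{prop:ex}
There are $\sigma,\theta>0$ and $C_0>2$ such that, for every $C\in[2,C_0]$, we have $D_0=(1,1)$, while $\Psi(\ul_t)\le\sqrt{t/\theta}$ for all $t\ge0$. In particular, the initial state is not fragile.
\end{proposition}

\noindent\textbf{Proof.} Let $d$ be blocking and $y=\Psi(d)$. If $y<2$, then $F^1(y)<d^1\wedge1$ and $F^2(y)\le d^2\wedge1$, and summing gives $y<y$. Hence $y\ge2$ and $d>1$. So $D_0=(1,1)$.

For a non-decreasing right-continuous scalar function $b\ge0$, put
\begin{equation}\label{G}
M^x_t=\sup_{s\le t}\,(b_s-\sigma^xB_s),\qquad \mG[b]_t=\frac C2\big(\E F^1(M^1_t)+\E F^2(M^2_t)\big).
\end{equation}
If $\mG[b]\le b$, then $(\E F^x(M^x))_{x=1,2}$ is a supersolution with boundary at most $b$, and so $\Psi(\ul)\le b$. We check this inequality for $b_0=0$ and $b_t=2^k$ on $[4^k\theta,4^{k+1}\theta)$, $k\in\mathbb Z$.

We may replace $F^1,F^2$ by the larger functions obtained without the cutoff at $2$. These satisfy $F^x(2y)=2F^x(y)$, so by scaling it is enough to consider $t\in[\theta,4\theta)$. Let $m=\min_{[1,4]}B$ and $B^*=\max_{[0,4]}|B|$. For $\sigma\leq 1$, the variable $M^x_t$ is stochastically dominated by
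\[
\max\big(\tfrac12+\sqrt\theta B^*,\;1-\sigma^x\sqrt\theta\,m\big).
\]
For $|z|\le\frac14$ we have $F^1(1+z)=\frac12-z^-$ and $F^2(1+z)=\frac12+z^+$. The event $\{\sqrt\theta B^*>\frac14\}$ contributes $o(\sqrt\theta)$ as $\theta\downarrow0$. Hence
\[
\E F^1(M^1_t)+\E F^2(M^2_t)\le1-\sqrt\theta\,\big(\E m^+-\sigma\,\E m^-\big)+o(\sqrt\theta).
\]
Take $\sigma<\E m^+/\E m^-$ and then $\theta$ small. The right-hand side becomes a constant less than $1$, which we call $2/C_0$. \ep

\begin{rmk}\label{rmk:ito}
Merging the two types gives a single-type system driven by $Z_0+\sigma(Z_0)B$, where $Z_0$ is uniform on $(0,2)$ and $\sigma(\cdot)$ takes two positive values. For $C\in(2,C_0]$, its initial state has $\varrho=\log(C/2)>0$ and is not fragile. With a constant volatility, the same state is fragile. So fragility is not determined by the state within the class of It\^o processes with bounded coefficients. In particular, \cite[Theorem 6.2]{NS2} and the verification of \cite[Assumption 3.1]{NS2} given there do not extend to such volatilities.
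\end{rmk}

\section{Uniqueness and finite particle systems}
\label{se:uniq}

\subsection{Uniqueness on networks}

Besides regular initial laws, we can treat those covered by the contraction argument of \cite{LS1}. Call the initial laws \emph{subcritical} if they have bounded densities $f^x$, $g$ is continuously differentiable near $1$, and the matrix
\[
A_{xx'}=\Big(\operatorname*{ess\,lim\,sup}_{y\downarrow0}f^x(y)\Big)\,C(x)\,\kappa(x,\{x'\})\,g'(1)
\]
has spectral radius less than $1$. For smooth $g$, this includes all bounded densities that vanish at zero, as assumed in \cite{FS2}.

\begin{theorem}\label{thm:uniq}
\begin{enumerate}[(a)]
\item For all initial laws, $\ol$ is a physical solution, and it is the largest one.
\item For all initial laws, two physical solutions that agree on $[0,t)$ for some $t>0$ agree on $[0,\infty)$.
\item If the initial laws are regular or subcritical, then $\ol=\ul$, and this is the only physical solution.
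\end{enumerate}
\end{theorem}

\noindent\textbf{Proof.} We know that $\ol_0=D_0$. For $t>0$, Proposition \ref{prop:core} and Theorem \ref{thm:main} give $\Delta\ol_t=D_t$. Every physical solution lies between $\ul$ and $\ol$ by Theorem \ref{thm:exist}. This proves (a). With Proposition \ref{prop:core}, it also proves (c) for regular laws. Part (b) follows from the latter by restarting at $t$ and using Lemma \ref{le:reg}.

In the subcritical case, choose $v>0$ with $Av<v$. Then $sv$ is blocking for small $s>0$, so $\ol_0=0$. Write $\Gamma[\ell]^x_t=\E F^x(\sup_{s\le t}(\Psi^x(\ell_s)-W^x_s))$, where $F^x$ is the distribution function of $\mu^x$. For $\ell=\ul$ and $\ell=\ol$, the supremum tends to zero as $t\downarrow0$. Hence the vector $e(t)=\sup_{s\le t}(\ol_s-\ul_s)$ satisfies $e(t)\le(A+o(1))\,e(t)$, and $e(t)=0$ for small $t$. Proposition \ref{prop:core} extends the equality $\ol=\ul$ to all times. \ep

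\medskip

Part (b) is the network version of the theorem of Munoz \cite{Mu} quoted in the introduction. Our proof uses no regularity of the boundaries.

\subsection{Arbitrary initial laws}

For one type, the hypothesis in Theorem \ref{thm:uniq}(c) is superfluous.

\begin{theorem}\label{thm:one}
Let $\mX$ be a singleton, and let $g\in C^2([0,1])$ with $g'>0$. Then, for every law of $Z_0$ on $(0,\infty)$, there is exactly one physical solution, namely $\ul=\ol$.
\end{theorem}

The choice $g(z)=z-1$, $\alpha=0$, $\sigma=1$ is the supercooled Stefan problem of \cite{DNS}, \cite{CRS}. The proof is given in Appendix B. For two types the statement is false.

\begin{theorem}\label{thm:non}
There is a system with two types, $g(z)=z-1$, equal connection weights, zero drifts and initial densities bounded by $2$ that has two distinct physical solutions. Neither of them jumps at time zero.
\end{theorem}

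\noindent\textbf{Proof.} Take the system of Proposition \ref{prop:ex} with $C=2$. For $n\ge0$ and numbers $e_n\in(0,1)$ to be chosen, change the density of $\mu^2$ to $1-e_n$ on $2^{-n}(\frac12,\frac58)$ and to $1+e_n$ on $2^{-n}(\frac58,\frac34)$. This lowers $F^2$ and keeps its values at the points $2^{-n}$. At $y=\frac582^{-n}$ we now have $F^1(y)+F^2(y)<y$, so the vector
\[
d^x=F^x(y)+\tfrac12\big(y-F^1(y)-F^2(y)\big),\quad x=1,2,
\]
is blocking. Thus $D_0=0$. By Theorems \ref{thm:exist}, \ref{thm:main} and \ref{thm:uniq}(a), both $\ul$ and $\ol$ are physical and vanish at time zero. The bound of Proposition \ref{prop:ex} remains valid, so $\Psi(\ul_{t_*})\le\frac14$ for $t_*=\theta/16$. We choose the $e_n$ so that $\Psi(\ol_{t_*})\ge\frac12$.

With $\mG$ as in \eqref{G}, let $b^n$ be the least non-decreasing right-continuous function such that $\mG[b]\le b$ and $b_0\ge2^{-n}$. Then $b^n-2^{-n}$ is the boundary of the least solution of the system obtained by deleting the mass in $(0,2^{-n}]$ and shifting the rest by $-2^{-n}$. In particular, $b^n$ depends only on $e_0,\ldots,e_{n-1}$. We arrange, by induction, that
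\begin{equation}\label{ind}
b^n_{t_*-}>\tfrac12,\quad n\ge0.
\end{equation}
This is clear for $n=0$. Given \eqref{ind} for $n$, write $b^{n+1,e}$ for the function $b^{n+1}$ when $e_n=e\in[0,1)$.

For $e=0$, the shifted system has step function densities whose sum is $1$ on $(0,2^{-n-1})$. As in Proposition \ref{prop:ex}, all of its blocking vectors satisfy $\Psi(d)\ge2^{-n-1}$. Theorem \ref{thm:main} gives $b^{n+1,0}_0\ge2^{-n}$, and so $b^{n+1,0}\ge b^n$.

As $e\downarrow0$, the function $F^2$ increases uniformly to its version for $e=0$, and $b^{n+1,e}$ increases to a limit $b^*$. By monotone convergence, $\mG[b^*]\le b^*$ for $e=0$. By the continuity of $B$, the right-continuous version of $b^*$ satisfies the same inequality, and hence dominates $b^{n+1,0}$. Therefore $b^{n+1,e}_{t_*-}>\frac12$ for small $e>0$, and we let $e_n$ be such a value.

Finally, $b=\Psi(\ell^\eps)$ satisfies $\mG[b]\le b$ and $b_0>0$, so it dominates some $b^n$. By \eqref{ind}, $\Psi(\ol_{t_*})\ge\frac12$. \ep

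\subsection{Convergence of the finite systems}

Take $N$ independent copies of each $Z^x$, and let $\Gamma^N$ be the operator $\Gamma$ with $\pp$ replaced by their empirical distribution. Its least fixed point $\ell^N$ describes the finite system in which every cascade is resolved round by round. The comparison with deterministic boundaries used below goes back to \cite{DT}; see also \cite{BFH}.

\begin{corollary}\label{cor:N}
In the setting of Theorem \ref{thm:uniq}(c), or of Theorem \ref{thm:one} with an atomless initial law, $\ell^N_t$ converges almost surely to the physical solution at each of its continuity points.
\end{corollary}

\noindent\textbf{Proof.} By the Glivenko--Cantelli theorem, $\Gamma^N[\ell^\eps]\to\Gamma[\ell^\eps]$ uniformly in time. So $\ell^\eps$ is eventually a supersolution for $\Gamma^N$, and $\limsup_N\ell^N_t\le\ol_t$.

For rational $t$, the vector $\lambda_t=\liminf_N\ell^N_t$ is deterministic by the Hewitt--Savage law. For a finite set $S$ of rationals in $[0,t]$ and $\delta>0$, the law of large numbers gives $\lambda^x_t\ge\pp(\max_{s\in S}(\Psi^x(\lambda_s)-Z^x_s)\ge\delta)$. Since $Z^x_0$ has no atoms, it follows that
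\[
\lambda^x_t\ge\pp\Big(\sup_{s\in\mathbb Q\cap[0,t]}\big(\Psi^x(\lambda_s)-Z^x_s\big)\ge0\Big).
\]
Hence $t\mapsto\lambda_{t+}$ is a supersolution, and $\liminf_N\ell^N_t\ge\ul_{t-}$. It remains to recall that $\ul=\ol$. \ep

\section{Appendix A}

Until the proof of Proposition \ref{prop:loc} we consider one type and drop it from the notation. We write $\mL=\frac{\sigma^2}2\partial^2+\alpha\partial$. The letters $c,K$ denote positive constants that may change from line to line.

\medskip

\noindent\textbf{Proof of Lemma \ref{le:reg}.} Let $b$ be the boundary. The density of $Z_t$ on $\{\tau\ge t\}$ is
\[
u(z)=\int\varphi(z-y)\,\pi(y,z)\,\mu(\dd y),
\]
where $\varphi$ is the density of $W_t$, and $\pi(y,z)$ is the probability that a Brownian bridge from $y$ to $z$ stays above $b$ on $[0,t)$. The function $\pi(y,\cdot)$ is non-decreasing. For $y>0$ and $z\le R$, we have $\partial_z\log\varphi(z-y)\ge-K$, with $K$ depending on $R$ and $t$ but not on $y$. Thus $u$ is bounded and
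\begin{equation}\label{mono}
e^{Kz}u(z)\text{ is non-decreasing on }(-\infty,R].
\end{equation}
In particular, $u$ has locally bounded variation. We may assume that $u\not\equiv0$.

By \eqref{mono} at time $t/2$, the density of the survivors at that time is at least $c$ on a unit interval to the right of $b_{t-}+1$. Let $u_1\le u$ be the contribution to $u$ of the constant density $c$ on this interval. Comparison with the constant boundary $b_{t-}$ shows that $u_1>0$ on $(b_{t-},\infty)$, and that $u_1(b_{t-}+z)\ge c_1z$ for $z\in(0,1)$ and some $c_1>0$. So (R1) holds for $\mu_{t-}$ at every $a>0$, and also at $a=0$ if $u$ has a positive right limit at $b_{t-}$.

Suppose that this limit is zero, and translate $b_{t-}$ to $0$. Staying above $b$ is a convex condition on the path. Gaussian measures are log-concave, and so are marginals of log-concave measures \cite{Pr}, \cite{Bo}. Hence $u_1$ is log-concave. For small $z>0$, put $z'=e\,u_1(z)/c_1\in(z,1)$. Then $u_1(z')\ge e\,u_1(z)$, and the concavity of $\log u_1$ gives
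\[
u_1'(z+)\ge u_1(z)/z'=c_1/e.
\]
The function $u-u_1$ also arises from a nonnegative measure at time $t/2$, so it satisfies \eqref{mono}. Consequently $\dd u\ge(c_1/e-Ku)\,\dd z$ near $0$. Since $u(0+)=0$, this implies (R2). \ep

\medskip

Now fix a non-decreasing right-continuous boundary $b$ with $b_0=0$. For a finite union of intervals $I$, the \emph{frozen times}, put
\[
\eta^I(t)=|I\cap[0,t]|,\qquad\psi^I(t)=t-\eta^I(t).
\]
For a finite measure $\mu$ on $\rr$, define the surviving mass and the loss by
\begin{align*}
\mu^I_t&=\int\pp\big(y+W_{\psi^I(s)}>b_s\text{ for all }s\le t,\;\;y+W_{\psi^I(t)}\in\cdot\,\big)\,\mu(\dd y),\\
L^I_t[\mu]&=|\mu|-|\mu^I_t|.
\end{align*}
We omit $I$ when it is empty, and we write $\mu P_r$ for the convolution of $\mu$ with the law of $W_r$. The constants below do not depend on $I$.

\begin{lemma}\label{le:couple}
If $I'\subset I$ and $r=\eta^I(t)-\eta^{I'}(t)$, then $\mu^{I'}_t\le(\mu P_r)^I_t$.
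\end{lemma}

\noindent\textbf{Proof.} Realize the two motions as $y+W_{\psi^{I'}(s)}$ and $y+W_{r+\psi^I(s)}$. They agree at $s=t$. For $s\le t$, we have $\psi^{I'}(s)\le r+\psi^I(s)\le\psi^{I'}(t)$, so $r+\psi^I(s)=\psi^{I'}(s')$ for some $s'\in[s,t]$. Since $b_{s'}\ge b_s$, the second motion survives whenever the first one does. \ep

\begin{lemma}\label{le:dens}
Let $0<S\le1$, and let $\beta:[0,S]\to[-\infty,\infty)$ be non-decreasing and right-continuous, with $\beta_S$ finite. Then $M=\sup_{s\le S}(\beta_s-W_s)$ has a density bounded by $KS^{-1/2}e^{-c(y-\beta_S)^2/S}$, where $c,K$ depend only on $\alpha,\sigma$.
\end{lemma}

\noindent\textbf{Proof.} Let $0<\iota\le\sqrt S$, $R=|y-\beta_S|$, and $\theta=\inf\{s:\,\beta_s-W_s\ge y\}$. We bound the probability of $\{y\le M\le y+\iota\}$ by $K\iota S^{-1/2}e^{-cR^2/S}$.

If $\theta>S/2$, then $M=M'-W_{S/2}$, where $M'=\sup_{s\in[S/2,S]}(\beta_s-W_s+W_{S/2})$. The variable $M'$ is independent of $W_{S/2}$, and $|M'-\beta_S|\le\sup_{s\in[S/2,S]}|W_s-W_{S/2}|$. The Gaussian density of $W_{S/2}$ gives the bound.

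If $\theta\le S/2$, then $W'=W_{\theta+\cdot}-W_\theta$ stays in $[-\iota,\infty)$ until time $S-\theta\ge S/2$. Given the past at $\theta$, this has probability at most $K\iota S^{-1/2}$, which suffices if $R\le6\sqrt S$. Otherwise, $\sup_{[0,S]}|W|\ge|M-\beta_S|\ge5R/6$, and there are two possibilities. The first is $\sup_{[0,\theta]}|W|\ge R/3$, which contributes a further factor $Ke^{-cR^2/S}$. The second is that $W'$ reaches $\sqrt S$ before going below $-\iota$, and then gains another $R/3$ within time $S$. These two events have probabilities at most $K\iota S^{-1/2}$ and $Ke^{-cR^2/S}$, and the strong Markov property completes the proof. \ep

\medskip

Let $\mu\ne0$ be regular, with density $f$, and let $\delta$ be as in Definition \ref{def:reg} for $a=0$. If (R2) holds and $f(0+)>0$, then (R1) holds on a smaller interval. So we may assume that either (R1) holds, or (R2) holds and $f(0+)=0$. Fix a smooth $\chi:\rr\to[0,1]$, compactly supported in $(-\delta,\delta)$ and equal to $1$ on $[-\delta/2,\delta/2]$. Under (R1), put
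\[
c_0=\inf_{(0,\delta)}f,\qquad\hat\mu(\dd y)=c_0\,\chi(y)\,\bone_{\{y>0\}}\,\dd y.
\]

\begin{lemma}\label{le:bulk}
There is a $T\in(0,1]$ such that the following holds for all $t\in(0,T]$ and all $I$, with $\eta=\eta^I(t)$.
\begin{enumerate}[(a)]
\item If (R2) holds and $f(0+)=0$, then $L_t[\mu]-L^I_t[\mu]\ge\omega(\eta)$, for a fixed non-decreasing function $\omega$ that is positive on $(0,T]$.
\item If (R1) holds, then $L_t[\mu]-L^I_t[\mu]\ge L_t[\hat\mu]-L^I_t[\hat\mu]-\eta\,\Theta(t)$, where
\[
\Theta(t)=K+Kt^{-1/2}\int e^{-c(y-b_t)^2/t}\,\nu(\dd y)
\]
for a fixed finite measure $\nu$ on $(0,\infty)$.
\end{enumerate}
\end{lemma}

\noindent\textbf{Proof. Step 1.} Let $\tilde M=\sup_{s\le t}(b_s-W_{\psi^I(s)})$, and let $W'$ be an independent copy of $W$. For $r\in[0,\eta]$, put $G_r(y)=\pp(\tilde M-W'_r\ge y)$. For $r>0$, the function $G_r$ is smooth and $\partial_rG_r=\mL G_r$; let $p_r=-G_r'$. Lemma \ref{le:couple} gives, for every finite absolutely continuous measure $\mu'$,
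\begin{equation}\label{duh}
L_t[\mu']-L^I_t[\mu']\ge\int(G_\eta-G_0)\,\dd\mu'=\lim_{r_0\downarrow0}\int_{r_0}^\eta\int\mL G_r\,\dd\mu'\,\dd r.
\end{equation}
If $\mu'$ has a compactly supported density $f_1$ of bounded variation on $\rr$, then
\begin{equation}\label{ibp}
\int\mL G_r\,\dd\mu'=\int p_r(y)\Big(\frac{\sigma^2}2\,\dd f_1(y)-\alpha f_1(y)\,\dd y\Big).
\end{equation}
The variable $\tilde M-W'_r$ is of the form in Lemma \ref{le:dens}, with $S=r+\psi^I(t)\le t$, $\beta=-\infty$ on $[0,r)$, and $\beta_S=b_t$. Since $\int_0^\eta(r+\psi^I(t))^{-1/2}\,\dd r\le2\eta t^{-1/2}$, we get
\begin{equation}\label{pbd}
\int_0^\eta p_r(y)\,\dd r\le K\eta\,t^{-1/2}e^{-c(y-b_t)^2/t}.
\end{equation}

\noindent\textbf{Step 2.} Fix $a\in(0,\delta/8)$, and take $T$ so small that $b_T<a$. By the strong Markov property at the first passage through $a$, for $y>a$,
\[
G_r(y)=\int_0^Sq(y-a,s)\,k(s)\,\dd s,\qquad q(z,s)=\frac z{\sigma\sqrt{2\pi s^3}}\,e^{-(z+\alpha s)^2/(2\sigma^2s)},
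\]
where $k\in[0,1]$ does not depend on $y$. For small $T$, we have $\mL q=\partial_sq\ge q$ and $-\partial_zq\ge q$ whenever $z\ge a$ and $s\le T$. Hence
\begin{equation}\label{far}
\min\big(\mL G_r(y),\,p_r(y)\big)\ge G_r(y)\ge\pp(-W_S\ge y),\quad y\ge2a.
\end{equation}
The same formula for $q$ shows that, uniformly in $t$, $r$ and $I$,
\begin{equation}\label{ratio}
\sup_{[\delta/2,\delta]}p_r\le o(1)\inf_{[2a,\delta/4]}p_r\quad\text{as }T\downarrow0.
\end{equation}

\noindent\textbf{Step 3.} For (b), write $f=c_0\chi+f_1+(1-\chi)f$ on $(0,\infty)$, where $f_1=(f-c_0)\chi\bone_{(0,\infty)}\ge0$. By \eqref{duh} and \eqref{far}, the last summand contributes a nonnegative amount to $L_t-L^I_t$. By \eqref{duh}--\eqref{pbd}, $f_1$ contributes at least $-\eta\,\Theta(t)$, with $\nu=(\dd f_1)^-$. This measure has no atom at $0$.

For (a), suppose first that $f$ vanishes near $0$. Choose $a$ so that $\mu$ is carried by $[2a,\infty)$. Then $\int\mL G_r\,\dd\mu\ge\int\pp(-W_S\ge y)\,\mu(\dd y)$ by \eqref{far}. Otherwise, let $f_1=f\chi\bone_{(0,\infty)}$. By (R2), the finite signed measure $\frac{\sigma^2}2\dd f_1-\alpha f_1\dd y$ is nonnegative outside $[\delta/2,\delta]$. It charges $[2a,\delta/4]$ for some $a>0$. Then \eqref{ibp}, \eqref{far} and \eqref{ratio} give $\int\mL G_r\,\dd\mu\ge c\,\pp(-W_S\ge\delta/4)$ for small $T$.

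In both cases the lower bound is a positive continuous function $\gamma(S)$ of $S\in[r,T]$. By \eqref{duh}, we can take $\omega(\eta)=\int_0^\eta\min_{[r,T]}\gamma\,\dd r$. \ep

\medskip

The next lemma says that the particles cannot be frozen for long without a noticeable reduction of the loss.

\begin{lemma}\label{le:cost}
Under (R1), there are $T,K>0$ with the following property. Let $0<t\le T/2$, and let $J\subset[t,2t]$ be an interval on which $b$ varies by at most $\sqrt t$. Let $I'\subset I$ be a finite union of disjoint intervals $[t_k,t_k+h)$ whose closures lie in $J$. If $L_{t_k}[\hat\mu]-L^I_{t_k}[\hat\mu]\le\gamma$ at each of their left endpoints, where $\gamma\ge0$, then
\[
|I'|\le K\sqrt t\,\big(\gamma+\eta^I(2t)+\sqrt h\big).
\]
\end{lemma}

\noindent\textbf{Proof. Step 1.} Let $u_s$ and $v_s$ be the densities of $\hat\mu_s$ and $\hat\mu^{I'}_s$; both are bounded by $c_0$. Put $\eta=\eta^I(2t)$ and $\rho(s)=\sup_z|\int_z^\infty(u_s-v_s)|$. We claim that
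\begin{equation}\label{kol}
\rho(s)\le\gamma':=\gamma+K\eta+K\sqrt h,\quad s\le2t.
\end{equation}
Since $\chi$ is smooth, $\hat\mu P_r$ exceeds $\hat\mu$ on $(0,\infty)$ by a measure of mass at most $Kr$. Mass starting in $(-\infty,0]$ is killed at once. Lemma \ref{le:couple}, applied to $\emptyset\subset I'$ and to $I'\subset I$, therefore gives
\[
\int(u_s-v_s)^+\le K\eta,\qquad L^I_s[\hat\mu]\le L^{I'}_s[\hat\mu]+K\eta.
\]
At $s=t_k$, the second inequality yields $\int(v_s-u_s)\le\gamma+K\eta$. Together with the first, this gives $\rho(t_k)\le\gamma+K\eta$.

For $s\in[t_k,t_k+h]$, we have $\int_z^\infty v_s=\int_{z\vee b_s}^\infty v_{t_k}$, while
\[
\Big|\int_z^\infty u_s-\int_{z\vee b_s}^\infty u_{t_k}\Big|\le2c_0\,\E\sup_{r\le h}|W_r|\le K\sqrt h.
\]
So \eqref{kol} holds on the closure of $I'$. Before $I'$ begins, $\rho=0$. On any interval free of $I'$, both densities evolve under the same kernel. The probability of surviving and ending above $z$ is a non-decreasing $[0,1]$-valued function of the starting point, so $\rho$ does not increase there. This proves \eqref{kol}.

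Consequently, $|\int\phi\,(u_s-v_s)|\le\gamma'\,\mathrm{TV}(\phi)$ for every $\phi$ vanishing near $-\infty$, where $\mathrm{TV}$ denotes total variation. The same holds for the left limits $u_{s-}$, $v_{s-}$.

\smallskip

\noindent\textbf{Step 2.} Let $\zeta(y)=1-e^{-y^+/\sqrt t}$, and set $\zeta'=\mL\zeta=0$ on $(-\infty,0]$. The total variations of $\zeta$, $\zeta'$ and $\mL\zeta$ are at most $1$, $2/\sqrt t$ and $K/t$. Let $s_1=\inf I'$, $s_2=\sup I'$, and $s(\beta)=\inf\{s:\,b_s\ge\beta\}$. It\^o's formula, applied to $\zeta$ of the distance to the boundary stopped at the killing time, gives
\begin{align*}
\Big[\int\zeta(z-b_s)\,v_s(z)\,\dd z\Big]_{s=s_1}^{s=s_2}
={}&\int_{[s_1,s_2]\setminus I'}\int\mL\zeta(z-b_s)\,v_s(z)\,\dd z\,\dd s\\
&-\int_{b_{s_1}}^{b_{s_2}}\int\zeta'(z-\beta)\,v_{s(\beta)-}(z)\,\dd z\,\dd\beta.
\end{align*}
The last term accounts for both the continuous part and the jumps of $b$. The same identity holds for $u$, with $[s_1,s_2]$ in place of $[s_1,s_2]\setminus I'$. Subtract the two identities, and use $u_{s_1}=v_{s_1}$, $s_2-s_1\le t$, $b_{s_2}-b_{s_1}\le\sqrt t$ and Step 1. The result is
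\begin{equation}\label{cost}
-\int_{I'}\int\mL\zeta(z-b_s)\,u_s(z)\,\dd z\,\dd s\le K\gamma'.
\end{equation}
For small $T$, we have $-\mL\zeta(y)\ge\frac{\sigma^2}{4t}e^{-y/\sqrt t}$ on $(0,\infty)$, and $b_T+3\sqrt T\le\delta/2$. Time reversal then shows that, for $s\le2t$ and $z-b_s\in[\sqrt t,2\sqrt t]$,
\begin{align*}
u_s(z)&=c_0\,\E\big[\chi(z-W_s);\ z-W_r>b_{s-r}\text{ for all }r\le s\big]\\
&\ge c_0\,\pp\Big(\sup_{r\le2t}|W_r|<\sqrt t\Big)\ge c.
\end{align*}
So the left-hand side of \eqref{cost} is at least $c|I'|/\sqrt t$. \ep

\medskip

\noindent\textbf{Proof of Proposition \ref{prop:loc}. Step 1: freezing the particles.} We use the above notation for each type $x$, with the boundary $b^x=\Psi^x(\ell)$, so that $L^x_t[\mu^x]=\ell^x_t$. If $\mu^x=0$, then $\Psi$ does not depend on the coordinate $x$. We set $\hat\ell^x=\eps$ for such types and disregard them.

Given $\eps>0$, choose $h\in(0,\eps]$ such that, for all $x$,
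\begin{equation}\label{h}
\E\Big[\sup_a\mu^x\big([a,\,a+\sup_{r\le h}|W^x_r|]\big)\Big]\le\eps.
\end{equation}
This is possible because the $\mu^x$ have no atoms. Let $t_k=kh$. We define a set $I$, common to all types, inductively: the step $[t_k,t_{k+1})$ belongs to $I$ if and only if
\begin{equation}\label{tight}
\ell^x_{t_k}-L^{x,I}_{t_k}[\mu^x]<2\eps\quad\text{for some }x.
\end{equation}
This condition involves only the earlier steps. Assign each frozen step to one type satisfying \eqref{tight}, which gives a partition $I=\bigcup_xI_x$. Write $\eta=\eta^I$ and $\psi=\psi^I$.

For the steps $k$ that are not frozen, the intervals $[\psi(t_k),\psi(t_k)+h)$ tile the range of $\psi$, except possibly its right endpoint. Set $\hat\ell_s=\ell_{t_k}$ on the $k$-th such interval. A particle that survives until $t_k$ with the frozen times $I$ also survives the boundary $\Psi^x(\hat\ell)$ until $\psi(t_k)$, when run at normal speed. By \eqref{h}, at most $\eps$ of this mass dies during the next $h$ units of time. Since \eqref{tight} fails,
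\[
\Gamma[\hat\ell]^x_s\le L^{x,I}_{t_k}[\mu^x]+\eps\le\hat\ell^x_s-\eps,\quad s\in[\psi(t_k),\psi(t_k)+h).
\]
Thus $\hat\ell$ is an $\eps$-supersolution on $[0,\psi(T))$ for any $T$, and $\hat\ell_s\le\ell_{s+\eta(T)}+\eps$ there. The proposition follows, with $T/2$ in place of $T$, once we find a $T>0$ such that $\eta(T)\to0$ as $\eps\downarrow0$.

\smallskip

\noindent\textbf{Step 2: bounding the frozen time.} Take $T$ so small that Lemmas \ref{le:bulk} and \ref{le:cost} apply. If type $x$ falls under Lemma \ref{le:bulk}(a), then $\omega(\eta(t_k))<2\eps$ at every step of $I_x$ with $t_k\le T$. Hence $|I_x\cap[0,T]|\to0$ as $\eps\downarrow0$.

Let type $x$ fall under Lemma \ref{le:bulk}(b), and drop it from the notation. For $t\le T/2$, partition $[t,2t]$ into the intervals
\[
J_j=\{s\in[t,2t]:\ j\sqrt t\le b_s<(j+1)\sqrt t\},\quad0\le j\le b_{2t}/\sqrt t,
\]
omitting the empty ones, and let $\Theta_j=\sup_{J_j}\Theta$. At each step of $I_x$ inside $J_j$, \eqref{tight} and Lemma \ref{le:bulk}(b) verify the hypothesis of Lemma \ref{le:cost} with $\gamma=2\eps+\eta(2t)\,\Theta_j$. Allowing for two incomplete steps, we get
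\[
|I_x\cap J_j|\le K\sqrt t\,\big(2\eps+\sqrt h+(1+\Theta_j)\,\eta(2t)\big)+2h.
\]
Moreover,
\[
\sum_j\sqrt t\,(1+\Theta_j)\le K(\sqrt t+b_{2t})+K\int\sum_{0\le j\le b_{2t}/\sqrt t}e^{-c(y/\sqrt t-j)^2}\,\nu(\dd y).
\]
The integrand is bounded, and it tends to zero as $t\downarrow0$ for every $y>0$, because $b_{2t}\to0$. So the right-hand side tends to zero. After decreasing $T$, independently of $\eps$, we obtain, for each fixed $t\le T/2$,
\[
|I_x\cap[t,2t]|\le\frac{\eta(2t)}{4|\mX|}+o(1)\quad\text{as }\eps\downarrow0.
\]
Summing over the types shows that $\bar\eta=\limsup_{\eps\downarrow0}\eta$ satisfies $\bar\eta(2t)\le\frac43\,\bar\eta(t)$ for all $t\le T/2$. Since $\bar\eta(t)\le t$, we conclude that $\bar\eta(T)\le(4/3)^n2^{-n}T$ for every $n$. Hence $\bar\eta(T)=0$. \ep

\section{Appendix B}

\noindent\textbf{Proof of Theorem \ref{thm:one}.} The case $C=0$ is trivial, so let $C>0$. By Theorem \ref{thm:uniq}(a), it suffices to show that any physical solution $\tilde\ell$ equals $\ell=\ul$. Let $b\le\tilde b$ be the two boundaries; we mark all objects associated with $\tilde\ell$ by a tilde. Let $H$ be the inverse of $\Psi|_{[0,1]}$, extended to a $C^2$ function on $\rr$. It has a positive derivative on $[0,\Psi(1)]$, and $H(b_t)=\ell_t$. Define
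\[
m_t(z)=H(z\vee b_t)-\pp(\tau\le t\text{ or }Z_t\le z),\qquad w_t=m_t-\tilde m_t.
\]
Define $m_{t-}$ in the same way, with $b_{t-}$ and $\{\tau<t\}$. Then $m_t=0$ on $(-\infty,b_t]$, the function $w$ is bounded, and $w_{0-}=0$. We show that $w_t^+=0$ by the classical method for $L^1$ contraction, based on Kato's inequality \cite{Ka}.

\smallskip

\noindent\textbf{Step 1: jumps.} The difference $m_t-m_{t-}$ vanishes outside $[b_{t-},b_t]$ and is bounded by $\Delta\ell_t$. The same is true for $\tilde m$. Hence $\sum_t\|w_t-w_{t-}\|_{L^1}<\infty$.

If $\tilde b_{t-}<z<\tilde b_t$, then $d=H(z)-\tilde\ell_{t-}$ is smaller than $\Delta\tilde\ell_t$ and so is not blocking. This means that $\tilde m_{t-}(z)\le0=\tilde m_t(z)$. Thus $\tilde m_t\ge\tilde m_{t-}$ almost everywhere. For $z\le b_t$ we have $w_t(z)=0$, and for $z>b_t$ we have $m_t(z)=m_{t-}(z)$. Therefore
\begin{equation}\label{jump}
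w_t^+\le w_{t-}^+\quad\text{almost everywhere, for every }t\ge0.
\end{equation}

\noindent\textbf{Step 2: the sign near the lower boundary.} By the Markov property, $\ell_{t+z^2}-\ell_t\ge c\,\pp(\tau>t,\,Y_t\le z)$ for $z\in(0,1]$. If $\ell$ is differentiable at $t$, the last probability is therefore $O(z^2)$. Since $H'>0$, it follows that, for almost every $t$ with $b_t<\tilde b_t$,
\begin{equation}\label{sign}
w_t=0\text{ on }(-\infty,b_t],\qquad w_t=m_t>0\text{ on some interval }(b_t,b_t+\delta_t).
\end{equation}

\noindent\textbf{Step 3: the equation for $w$.} Let $\phi\in C_c^\infty(\rr)$ and $\Xi(z)=\int_{-\infty}^z\phi$. Then
\[
\int\phi\,m_t=\int\phi(z)\,H(z\vee b_t)\,\dd z-\int\phi+\E[\Xi(Z_t);\,\tau>t].
\]
Let $\ell^c$ be the continuous part of $\ell$. The continuous part of the differential of the first term is $\Xi(b_t)\,\dd\ell^c_t$. In the last term, we apply It\^o's formula and note that $Z_\tau=b_\tau$ whenever $\tau$ is a continuity point of $b$. The particles killed at such times contribute $-\Xi(b_t)\,\dd\ell^c_t$. These two contributions cancel. With $u_s$ the density of $Z_s$ on $\{\tau>s\}$, we obtain
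\[
\int\phi\,(m_t-m_{0-})=\int_0^t\!\int\Big(\frac{\sigma^2}2\phi'+\alpha\phi\Big)u_s\,\dd z\,\dd s+\sum_{0\le s\le t}\int\phi\,(m_s-m_{s-}).
\]
For $s>0$, we have $u_s-\tilde u_s=H'\bone_{(b_s,\tilde b_s)}-\partial_zw_s$. Subtract the identity for $\tilde m$ and integrate by parts. Apart from its jumps in time, $w$ then satisfies, in the sense of distributions,
\begin{align*}
\partial_tw&=\frac{\sigma^2}2\,\partial_z^2w-\alpha\,\partial_zw+S_t,\\
S_t&=\frac{\sigma^2}2\big(H'(\tilde b_t)\,\delta_{\tilde b_t}-H'(b_t)\,\delta_{b_t}\big)+\Big(\alpha H'-\frac{\sigma^2}2H''\Big)\bone_{(b_t,\tilde b_t)}.
\end{align*}

\noindent\textbf{Step 4: contraction.} Choose $\lambda>0$ so that $\frac{\sigma^2}2\lambda H'\ge\sigma^2|H''|+|\alpha|H'$ on $[0,\Psi(1)]$. Let $j_\iota$ be a smooth probability density that is positive exactly on $(-\iota,\iota)$. Put $w^\iota_t=w_t*j_\iota$ and
\[
V(t)=\int e^{-\lambda z}\,w_t^+\,\dd z,\qquad V^\iota(t)=\int e^{-\lambda z}\,(w^\iota_t)^+\,\dd z.
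\]
For each $z$, the function $t\mapsto w^\iota_t(z)$ is the sum of an absolutely continuous function and summable jumps. We apply the chain rule to its positive part, and we use Kato's inequality $\bone_{\{v>0\}}v''\le(v^+)''$ for smooth $v$. With $K=\frac{\sigma^2}2\lambda^2+|\alpha|\lambda$, this gives
\begin{equation}\label{V}
\begin{split}
V^\iota(t)&\le K\int_0^tV^\iota(s)\,\dd s+\int_0^tR^\iota(s)\,\dd s+\sum_{0\le s\le t}\Delta V^\iota(s),\\
R^\iota(s)&=\int e^{-\lambda z}\,\bone_{\{w^\iota_s>0\}}\,(S_s*j_\iota)\,\dd z.
\end{split}
\end{equation}
The functions $R^\iota$ are bounded uniformly in $\iota\le1$. If $b_s=\tilde b_s$, then $R^\iota(s)=0$. If \eqref{sign} holds at time $s$, then $w^\iota_s>0$ on $(b_s-\iota,b_s+\iota)$ for small $\iota$. The whole negative point mass of $S_s$ is then counted in $R^\iota(s)$, and
\begin{align*}
\limsup_{\iota\downarrow0}R^\iota(s)&\le\frac{\sigma^2}2\Big[e^{-\lambda z}H'(z)\Big]_{b_s}^{\tilde b_s}+\int_{b_s}^{\tilde b_s}e^{-\lambda z}\Big|\alpha H'-\frac{\sigma^2}2H''\Big|\,\dd z\\
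&\le\int_{b_s}^{\tilde b_s}e^{-\lambda z}\Big(\sigma^2|H''|+|\alpha|H'-\frac{\sigma^2}2\lambda H'\Big)\dd z\le0.
\end{align*}
By Step 1 and dominated convergence, the sum in \eqref{V} tends to $\sum_{s\le t}\Delta V(s)$, which is nonpositive by \eqref{jump}. Letting $\iota\downarrow0$ and using Fatou's lemma, we obtain $V(t)\le K\int_0^tV(s)\,\dd s$. Hence $V\equiv0$.

If $b_t<\tilde b_t$ for some $t$, then the same holds on an interval, by right-continuity. At almost every time in that interval, \eqref{sign} gives $V>0$, a contradiction. Thus $b=\tilde b$ and $\ell=\tilde\ell$. \ep

\end{document}
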